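\documentclass[a4paper,12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Lap{{\mathcal L}}
\def\nn{{\mathfrak n}}
\def\eps{\varepsilon}
\def\id{{\rm id}}
\def\jp#1{{\langle{#1}\rangle}}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\def\bF{{\mathbf F}}
\def\bG{{\mathbf G}}
\def\bal{{\boldsymbol\alpha}}
\def\bbe{{\boldsymbol\beta}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Groups of analytic and Gevrey diffeomorphisms]
{Simplicity of the groups of analytic and Gevrey diffeomorphisms of
compact Lie groups and compact manifolds}
\author{Claude}
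\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the identity component of the group of real analytic
diffeomorphisms of a closed connected manifold is a simple group. This answers a
question going back to Herman, who treated the torus in 1974. We prove the same
for the Gevrey-Roumieu and Gevrey-Beurling classes of every order $s>1$, and for
more general classes, quasianalytic or not, given by the decay of Fourier
coefficients. The proof combines the description of these classes through the
spectrum of the Laplace-Beltrami operator with a fragmentation theorem which does
not need compact supports. On a compact Lie group or homogeneous space it follows
that these groups are generated by the conjugates of one translation.
\end{abstract}

\maketitle

\section{Introduction}

Gevrey functions on a compact manifold can be recognised locally, from the growth
of their derivatives, or globally, from the decay of their Fourier coefficients.
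The global description was established by Dasgupta and Ruzhansky, first on compact
Lie groups and homogeneous spaces \cite{DR1} and then on all compact analytic
manifolds \cite{DR2}. The analytic case is due to Seeley \cite{Se}. Our purpose is
to apply this description to a nonlinear problem where the lack of localisation has
been the main obstacle. We show that the analytic diffeomorphisms isotopic to the
identity form a simple group, and that so do the Gevrey diffeomorphisms of any
given order.

Recall that a function on a compact analytic manifold $M$ belongs to the
Gevrey-Roumieu class $\gamma_s(M)$, $s\geq1$, if in analytic charts it satisfies
locally
$$
|\partial^\alpha u(x)|\leq CA^{|\alpha|}(\alpha!)^s
$$
for some $A$ and $C$. It belongs to the Gevrey-Beurling class $\gamma_{(s)}(M)$,
$s>1$, if $A>0$ can be taken arbitrarily small. The class $\gamma_1(M)$ consists of
the analytic functions. It contains no cut-off functions, so here global methods
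are indispensable.

The description in \cite{DR1} has been applied mostly to linear questions, such as
wave equations \cite{GR}, global hypoellipticity \cite{KMR}, and factorisation with
respect to convolution \cite{DHV}. On the torus, Fourier series also solve a
factorisation problem with respect to composition. Let $f\neq\id$ and $g$ be analytic
diffeomorphisms of $\mathbb T^n$ isotopic to the identity. Herman \cite{He} proved,
using small divisor theory, that
\begin{equation}\label{EQ:problem}
g=(h_1f^{\pm1}h_1^{-1})\cdots(h_mf^{\pm1}h_m^{-1})
\end{equation}
for some diffeomorphisms $h_1,\ldots,h_m$ of the same kind. In other words, their
group is simple. One is led to ask whether this remains true on other compact Lie
groups, on homogeneous spaces, and on all compact manifolds.

For $C^\infty$ diffeomorphisms the answer is positive by Thurston's theorem
\cite{Th}, and Mather \cite{Ma} proved it for $C^r$ diffeomorphisms with
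$r\neq\dim M+1$. Both proofs, as well as Epstein's passage from perfectness to
simplicity \cite{Ep}, rest on fragmentation, that is, on writing a diffeomorphism
as a product of diffeomorphisms with small supports. This is impossible in the
analytic class. The closest earlier work is that of Tsuboi \cite{Ts}, where the
question is discussed. He proved that the analytic group is perfect for several
classes of manifolds with circle actions, including those with a free action. To
our knowledge, simplicity was known only for tori, so that it was open for
${\rm SU}(2)$ and $\mathbb S^2$, and even perfectness was open for surfaces of higher
genus. Groups of ultradifferentiable diffeomorphisms have been studied as Lie
groups, see e.g. \cite{KMRa}, but we know of no results on their simplicity.

Our substitute for a diffeomorphism supported in an open set $U$ is one which is
much more regular outside $U$ than on $U$. Conjugating it by a map that magnifies
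$U$, we make it more regular everywhere. Thus, modulo any non-trivial normal
subgroup, we can improve the rate of decay of the Fourier coefficients of a
diffeomorphism. This leaves finitely many low frequencies, which are removed by
commutators, and a fixed point theorem finishes the proof. The combination of
rescaling with a fixed point argument is Mather's idea \cite{Ma}. The splitting
behind our fragmentation is modelled on Forstneri\v c's splitting lemma for
biholomorphic maps \cite{Fo}, which we combine with Moser's technique of
approximation by analytic functions \cite{Mo}.

The results are stated in Section \ref{SEC:Res}. In Section \ref{SEC:approx} we
translate the decay of Fourier coefficients into holomorphic approximation, and in
Section \ref{SEC:comp} we estimate the group operations. The fragmentation theorem
is proved in Section \ref{SEC:frag}, and simplicity in Section \ref{SEC:normal}.

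The letters $C$ and $c$ stand for positive constants whose values may vary from one
occurrence to the next.

\section{Results}
\label{SEC:Res}

Throughout, $M$ is a compact connected real analytic manifold without boundary, of
dimension $n\geq1$. By the Morrey-Grauert theorem \cite{Gr} we may assume that $M$
is an analytic submanifold of some $\R^d$. Maps $M\to M$ will be regarded as
$\R^d$-valued functions, so that they can be added and subtracted.

We fix an analytic Riemannian metric on $M$, with its normalised measure and its
Laplace-Beltrami operator $\Lap$. On a compact homogeneous space one can take an
invariant metric. Let $e_0,e_1,\ldots$ be a real orthonormal basis of $L^2(M)$ with
$-\Lap e_j=\lambda_j^2e_j$. For a scalar or vector-valued function $u$ we write
$$
\widehat u(j)=\int_Mu(x)e_j(x)\,dx,\qquad \jp j=(1+\lambda_j^2)^{1/2}.
$$
Our starting point is the following characterisation. For $s\geq1$, we have
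$u\in\gamma_s(M)$ if and only if
\begin{equation}\label{EQ:DR}
\sup_j\,e^{B\jp j^{1/s}}|\widehat u(j)|<\infty
\end{equation}
for some $B>0$. For $s>1$, we have $u\in\gamma_{(s)}(M)$ if and only if
\eqref{EQ:DR} holds for every $B>0$. See \cite[Theorems 2.3 and 2.6]{DR1} for groups
and homogeneous spaces, and \cite{Se,DR2} for general $M$.

We will allow other rates of decay as well. This will also give us the
Gevrey-Beurling case.

\begin{defi}
A \emph{weight} is a function $w:[1,\infty)\to[1,\infty)$ with $w(1)=1$ such that
$w(t)/t$ is non-increasing and, for some $\vartheta\in(0,1]$, $w(t)/t^\vartheta$ is
non-decreasing. We put
$$
\|u\|_B=\sup_j\,e^{Bw(\jp j)}|\widehat u(j)|.
$$
The Roumieu (R) class $\gamma_w(M)$ consists of all $u$ with $\|u\|_B<\infty$ for
some $B>0$. The Beurling (B) class $\gamma_{(w)}(M)$ consists of all $u$ with
$\|u\|_B<\infty$ for every $B>0$.
\end{defi}

The weights $t^{1/s}$ give the Gevrey classes, and $t/(1+\frac12\log t)$ gives a
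quasianalytic class larger than the analytic one. For $B>0$ the norm $\|\cdot\|_B$
dominates every $C^k$ norm. We also have
\begin{equation}\label{EQ:interp}
\|u\|_B^2\leq\|u\|_{2B}\,\sup_M|u|.
\end{equation}

\begin{defi}
We denote by $\Diff_w(M)$, respectively $\Diff_{(w)}(M)$, the set of $C^\infty$
diffeomorphisms of $M$ which are \emph{smoothly isotopic to the identity} and whose
components belong to $\gamma_w(M)$, respectively $\gamma_{(w)}(M)$. For
$w(t)=t^{1/s}$ we write $\Diff_s(M)$ and $\Diff_{(s)}(M)$.
\end{defi}

By \eqref{EQ:DR}, the last two sets are the identity components of the usual groups
of Gevrey diffeomorphisms.

\begin{thm}\label{THM:Gevrey}
Let $M$ be a compact connected real analytic manifold without boundary.\\
{\rm\bf (R)} The group $\Diff_s(M)$ is simple for every $1\leq s<\infty$. In
particular, the identity component of the group of real analytic diffeomorphisms of
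$M$ is simple.\\
{\rm\bf (B)} The group $\Diff_{(s)}(M)$ is simple for every $1<s<\infty$.
\end{thm}

This is a special case of the following theorem.

\begin{thm}\label{THM:main}
Let $w$ be a weight.\\
{\rm\bf (R)} $\Diff_w(M)$ is a simple group.\\
{\rm\bf (B)} If $w(t)/t\to0$ as $t\to\infty$, then $\Diff_{(w)}(M)$ is a simple
group.
\end{thm}

The condition in (B) cannot be dropped. For $w(t)=t$ the Beurling class on the
circle consists of entire functions, and it is not stable under taking inverse
maps.

\begin{cor}\label{COR}
Let $\mathcal G$ be one of the groups in Theorem \ref{THM:Gevrey}, and let
$g\in\mathcal G$. Then $g$ is a finite product of commutators in $\mathcal G$. It is
also a finite product of time-one maps of vector fields of the same class. If
$M=G/H$ for a compact connected Lie group $G$, and $f$ is the translation by any
element of $G$ which acts non-trivially, then \eqref{EQ:problem} holds with some
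$h_1,\ldots,h_m\in\mathcal G$.
\end{cor}

Indeed, in each case the products in question form a non-trivial normal subgroup.
We note that our proof gives no uniform bound for the number of factors. It uses
local dilations, so it does not cover volume-preserving or symplectic
diffeomorphisms.

\section{Gevrey classes and holomorphic approximation}
\label{SEC:approx}

We begin with the complexification of $M$. The nearest point projection onto $M$
extends to a holomorphic map $\pi$ of a neighbourhood of $M$ in $\C^d$, with
$\pi\circ\pi=\pi$. For small $R>0$ the map
$$
(x,v)\mapsto z=\pi(x+iv)=x+iv+O(|v|^2),\qquad x\in M,\ v\in T_xM,\ |v|<R,
$$
is a diffeomorphism onto an $n$-dimensional complex submanifold $X$ of $\C^d$, onto
which $\pi$ retracts the points near $M$. We write $x=x(z)$ and $|v|=\rho(z)$. Then
$\rho=|\im z|(1+O(\rho))$. Taking $R$ small, we may assume that $\rho\leq2|\im z|$,
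that the smooth function $\rho^2$ is uniformly strictly plurisubharmonic, and that
$\Lap$ extends to $X$ with bounded holomorphic coefficients.

From now on all lengths and operator norms are Euclidean. For $z\in X$, the matrix
$P(z)=D\pi(z)$ is a projection of $\C^d$ onto $T_zX$. By Taylor's formula for $\pi$,
\begin{equation}\label{EQ:tangent}
z'-z=P(z)(z'-z)+O(|z'-z|^2)\qquad\text{for }z,z'\in X.
\end{equation}
For a function $u$ on $X$ or on $M$, $Du$ is its differential on the tangent space,
and $\nabla u=Du\,P$.

A \emph{profile} is a smooth positive function $\psi$ on $M$, possibly constant. It
defines the tube
$$
M[\psi]=\{z\in X:\rho(z)<\psi(x(z))\}.
$$
All tubes below are understood to lie in $M[R/2]$. A holomorphic map on a tube is
called \emph{real} if it takes real values on $M$.

Fix $\psi$ and let $0<\delta<t\leq1$. If $z\in M[(t-\delta)\psi]$, then $\pi$ maps the
ball in $\C^d$ with centre $z$ and radius $c\delta$ into $M[t\psi]$. Hence, for $u$
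holomorphic on $M[t\psi]$ and any $z'\in M[t\psi]$, the Cauchy and mean value
inequalities give
\begin{equation}\label{EQ:Cauchy}
\begin{gathered}
\|\nabla u(z)\|\leq C\delta^{-1}\sup|u|,\qquad
|u(z)-u(z')|\leq C\delta^{-1}|z-z'|\sup|u|,\\
|u(z)|\leq C\delta^{-n}\|u\|_{L^2(M[t\psi])}.
\end{gathered}
\end{equation}

We say that a holomorphic map $F$ on a tube is \emph{$\eta$-close} to a $C^1$ map $f$
on $M$ if, on that tube,
$$
|F(z)-f(x(z))|+\|\nabla F(z)-\nabla f(x(z))\|\leq\eta.
$$

\begin{lemma}\label{L:map}
{\rm (a)} If $F:M[\psi]\to X$ is real and $\|DF\|\leq\Lambda$, then
$\rho(F(z))\leq4\Lambda\rho(z)$.\\
{\rm (b)} Let $f:M\to M$ be $C^1$, and let $\psi,\psi'$ be profiles with
$\psi\|Df\|<\psi'\circ f$ on $M$. Then there is $\eta>0$ such that, for $t\leq\eta$,
every real map $F:M[t\psi]\to X$ which is $\eta$-close to $f$ takes values in
$M[t\psi']$.
\end{lemma}

\begin{proof}
Let $z=\pi(x+iv)$. The path $\pi(x+i\tau v)$, $0\leq\tau\leq1$, stays in the tube, and
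its length is $(1+O(|v|))|v|\leq2|v|$. Since $F(x)$ is real, we have
$|\im F(z)|\leq|F(z)-F(x)|$. Integration along the path gives (a). In case (b) it
gives
$$
\rho(F(z))\leq t\big(\psi(x)\|Df(x)\|+O(\eta)\big),
$$
while $x(F(z))=f(x)+O(\eta)$. The claim follows by compactness of $M$.
\end{proof}

The next estimates are classical, cf. \cite{Se}. We include the proof since we need
their uniformity in the width of the tube.

\begin{lemma}\label{L:eigen}
If $R$ is small enough, there is $A_0\geq1$ with the following properties.\\
{\rm (a)} A linear combination $u$ of the $e_j$ with $\jp j\leq\mu$ extends
holomorphically to $X$, and $|u(z)|\leq C\mu^ne^{A_0\mu\rho(z)}\|u\|_{L^2(M)}$.\\
{\rm (b)} If $u$ is holomorphic on $M[r]$, then
$|\widehat u(j)|\leq Ce^{-r\jp j/A_0}\sup_{M[r]}|u|$.
\end{lemma}

\begin{proof}
(a) The function $U(x,y)=\sum\widehat u(j)\cosh(\lambda_jy)e_j(x)$ solves the analytic
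elliptic equation $(\partial_y^2+\Lap)U=0$ on $M\times(-1,1)$. By the interior
analyticity estimates \cite[Section 7.5]{Ho}, $u=U(\cdot,0)$ extends to a fixed
complex neighbourhood of $M$, where it is bounded by
$C\|U\|_{L^2}\leq Ce^\mu\|u\|_{L^2}$. On $M$ it is bounded by $C\mu^n\|u\|_{L^2}$, by the
Sobolev embedding. For a unit vector $e\in T_xM$, we apply the two constants theorem
to $\zeta\mapsto u(\pi(x+\zeta e))$ on an upper half-disc of fixed radius. The
harmonic measure of the semicircle at $i\rho$ is at most $C\rho$, and (a) follows.

(b) Applying Cauchy's inequalities on $k$ nested tubes, we get
$|(I-\Lap)^ku|\leq(C_1k/r)^{2k}\sup|u|$ on $M$. Hence
$|\widehat u(j)|\leq(C_1k/(r\jp j))^{2k}\sup|u|$. Now take for $k$ the integer part of
$r\jp j/(eC_1)$.
\end{proof}

In particular, $\gamma_w(M)$ contains all analytic functions, because $w(t)\leq t$.

We now fix a weight $w$. It is continuous, strictly increasing and unbounded. For a
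small parameter $B>0$ and $l=0,1,\ldots$, we define $\mu_l$, $m_l$ and $r_l$ by
$$
w(\mu_l)=(3/2)^l,\qquad m_l=Bw(\mu_l),\qquad r_l=m_l/\mu_l.
$$
Then $\mu_0=1$, $\mu_{l+1}\leq(3/2)^{1/\vartheta}\mu_l$, and $B=r_0\geq r_1\geq\cdots$.
The sequences $\mu_l$ and $r_l^{-1}$ grow at most geometrically. So for all $k$ and
all $\eta>0$ we have
\begin{equation}\label{EQ:sum}
\sum_{l\geq0}\big(2^l\mu_lr_l^{-1}\big)^ke^{-\eta m_l}<\infty.
\end{equation}
In what follows the constants $C$, and the meaning of ``small'' for norms, may depend
on $B$, on the profiles and on the rates $\theta$ below. They never depend on $l$.

\begin{defi}
Let $\psi$ be a profile and let $\frac14\leq\theta\leq1$. An \emph{approximation of
type $(\psi,\theta)$} is a sequence $\bu=(u_l)_{l\geq0}$ of vector-valued holomorphic
functions $u_l$ on $M[r_l\psi]$ such that, with $u_{-1}=0$,
$$
|\bu|=|\bu|_{\psi,\theta}:=\sup_{l\geq0}\,e^{\theta m_l}\sup_{M[r_l\psi]}|u_l-u_{l-1}|<\infty.
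$$
Its limit on $M$ is denoted by $u_\infty$. A \emph{chain of type $(\psi,\theta)$} is a
sequence $\bF$ of real holomorphic maps $F_l:M[r_l\psi]\to X$ such that $(F_l-\id)$ is
an approximation of this type. The norm of the latter is the \emph{size} $|\bF|$ of
the chain, and we put $F_{-1}=\id$.
\end{defi}

Decreasing $\psi$ or $\theta$ does not increase the norm. In the analytic case
$r_l=B$ for all $l$, and $u_\infty$ is holomorphic on $M[B\psi]$. In general $\psi(x)$
measures the regularity of $u_\infty$ near $x$. Constant profiles correspond to the
decay of Fourier coefficients, as we now show.

\begin{prop}\label{P:Fourier}
There are a constant $a>0$ and a function $\kappa(L)>0$, both independent of $B$,
with $\kappa(L)\to\infty$ as $L\to\infty$, such that the following holds.\\
{\rm (a)} The partial sums $u_l=\sum_{\jp j<\mu_{l+1}}\widehat u(j)e_j$ satisfy
$|\bu|_{a,1/2}\leq C\|u\|_B$.\\
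{\rm (b)} For a constant profile $L$, every approximation satisfies
$\|u_\infty\|_{\kappa(L)B}\leq C|\bu|_{L,1/4}$.
\end{prop}

\begin{proof}
(a) By Weyl's law, $\|u_l-u_{l-1}\|_{L^2(M)}\leq C\mu_{l+1}^{n/2}e^{-m_l}\|u\|_B$. With
$a=(3/2)^{-1/\vartheta}/(4A_0)$ we have $A_0\mu_{l+1}ar_l\leq m_l/4$. It remains to use
Lemma \ref{L:eigen}(a) and \eqref{EQ:sum}.

(b) Put $q=L/A_0$. By Lemma \ref{L:eigen}(b),
$$
|\widehat{u_\infty}(j)|\leq C|\bu|\sum_le^{-m_l/4-qr_l\jp j}
\leq C|\bu|\sum_le^{-m_l/8}e^{-\frac B8w(\mu_l)(1+q\jp j/\mu_l)}.
$$
For all $\mu,t\geq1$ we have $w(t)\leq w(\mu)(1+t/\mu)$. We use this with $t=q\jp j$ if
$q\geq1$, and with $t=\jp j$ if $q<1$. It gives
$$
w(\mu_l)(1+q\jp j/\mu_l)\geq\min\{q,q^\vartheta\}\,w(\jp j).
$$
So we can take $\kappa(L)=\frac18\min\{q,q^\vartheta\}$.
\end{proof}

For a chain $\bF$ of type $(\psi,\theta)$ and any $\sigma<1$, \eqref{EQ:Cauchy} and
\eqref{EQ:sum} imply that
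\begin{equation}\label{EQ:C1}
|F_l-\id|+\|\nabla(F_l-\id)\|\leq C|\bF|\qquad\text{on }M[\sigma r_l\psi],
\end{equation}
and that $F_l\to F_\infty$ in $C^1(M)$. Together with Proposition \ref{P:Fourier}(b),
this shows that $F_\infty\in\Diff_w(M)$ if $|\bF|$ is small.

For $u:M\to\R^d$ with $\|u\|_B$ small, we write
$$
[u]=\pi(\id+u).
$$
With the partial sums $u_l$, the maps $\pi(\id+u_l)$ form a chain of type $(a,\frac12)$
and size at most $C\|u\|_B$, whose limit is $[u]$. We call it the \emph{Fourier chain}
of $[u]$. Note that $[g-\id]=g$ for $g:M\to M$.

A fixed function has approximations with any profile, once $B$ is small enough.

\begin{lemma}\label{L:fixed}
Let $u\in\gamma_w(M)$ be real and vector-valued, and let $L,\eta>0$. For all small $B$,
$u$ is the limit of an approximation of type $(L,1)$ whose terms are all real and
$\eta$-close to $u$. If $u$ maps $M$ to $M$, the terms can be taken to form a chain.
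\end{lemma}

\begin{proof}
Fix a small $B'$ with $\|u\|_{B'}<\infty$, and let $r_l'$ be the corresponding radii.
By Proposition \ref{P:Fourier}(a), \eqref{EQ:Cauchy} and \eqref{EQ:sum}, the partial
sums $u_l$ converge to $u$ in $C^1(M)$. Moreover, $\nabla u_l$ and $\nabla\nabla u_l$ are
bounded on $M[ar_l'/2]$ uniformly in $l$. Take the sequence $u_{\max\{l,l_0\}}$ with
$l_0$ large. Since $m_l$ and $r_l$ are proportional to $B$, it is of type $(L,1)$ for
small $B$. Its terms are $(\eta/2+O(B))$-close to $u$ on $M[Lr_l]$. For the last claim
we start from a smaller $\eta$ and compose with $\pi$.
\end{proof}

\section{Composition, inversion and conjugation}
\label{SEC:comp}

We write $\bu\circ\bF$ for the sequence $(u_l\circ F_l)$.

\begin{lemma}\label{L:comp}
{\rm (a)} Let $\bu$ be an approximation of type $(\psi,\theta)$ and $\bF$ a chain of type
$(\psi',\theta)$. Suppose that $F_l(M[r_l\psi'])\subset M[\sigma r_l\psi]$ for some
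$\sigma<1$ and all $l\geq0$. Then for $\theta'<\theta$ we have
$$
|\bu\circ\bF|_{\psi',\theta'}\leq C(1+|\bF|)|\bu|.
$$
If in addition $\psi'\leq\psi$, then $|\bu\circ\bF-\bu|_{\psi',\theta'}\leq C|\bF||\bu|$.\\
{\rm (b)} Let $\bF$ be a chain of type $(L,\theta)$, with $L$ constant. Suppose that
$\|DF_l\|\leq\Lambda$, and that each $F_l|_M$ is a diffeomorphism with
$\Lambda$-Lipschitz inverse. Then the inverses extend to a chain of type
$(c_\Lambda L,\theta)$ and size at most $C|\bF|$, where $c_\Lambda>0$ depends only on
$\Lambda$ and $M$.
\end{lemma}

\begin{proof}
(a) Put $d_l=u_l-u_{l-1}$. The increments of $\bu\circ\bF$ are
$$
d_l\circ F_l+(u_{l-1}\circ F_l-u_{l-1}\circ F_{l-1}).
$$
The first term is at most $|\bu|e^{-\theta m_l}$. By \eqref{EQ:Cauchy}, the bracket is at
most $Cr_l^{-1}|\bu||\bF|e^{-\theta m_l}$, and so is $d_l\circ F_l-d_l$ if
$\psi'\leq\psi$. Now use \eqref{EQ:sum}.

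(b) Near $x\in M$ we use the chart $\xi\mapsto\pi(x+\xi)$, $\xi\in T_xM\otimes\C$, and
similarly near $F_l(x)$. By Cauchy's inequality, on a ball of radius $c_1Lr_l$ about
$x$ the differential of $F_l$ in these charts differs from its value at $x$ by at most
$1/(2\Lambda)$. So $F_l$ is uniformly bi-Lipschitz on this ball, and the image contains
the ball of radius $c_2Lr_l$ about $F_l(x)$. The local inverses extend
$(F_l|_M)^{-1}$. By the identity theorem they define a real holomorphic map
$F_l^{-1}$ on $M[c_\Lambda Lr_l]$, for small $c_\Lambda$.

Let $\eps_l=|\bF|e^{-\theta m_l}$. On $M$ we have
$|F_l^{-1}-F_{l-1}^{-1}|\leq\Lambda\eps_l$. Let $\zeta\in M[c_\Lambda Lr_l]$, and put
$z=F_l^{-1}(\zeta)$ and $z'=F_{l-1}^{-1}(\zeta)$. Both points lie within
$\Lambda\eps_l+O(c_\Lambda Lr_l)$ of $F_{l-1}^{-1}(x(\zeta))$. If
$\eps_l\geq c_\Lambda Lr_l$, this gives $|z-z'|\leq C\eps_l$. Otherwise, for $c_\Lambda$
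small, both lie in a ball on which $F_{l-1}$ is bi-Lipschitz, and
$$
|z-z'|\leq C|F_{l-1}(z)-F_{l-1}(z')|=C|F_{l-1}(z)-F_l(z)|\leq C\eps_l.
$$
This proves (b).
\end{proof}

\begin{prop}\label{P:group}
Let $u\in\gamma_w(M)$ be real and vector-valued.\\
{\rm (a)} We have $\nabla u\in\gamma_w(M)$. There is $B'>0$ such that
$\|yu\|_{B'}<\infty$ for all bounded holomorphic functions $y$ on $X$.\\
{\rm (b)} For every complex neighbourhood $\mathcal V$ of $u(M)$ there are $B'>0$ and $C$
such that $\|H(u)\|_{B'}\leq C\sup_{\mathcal V}|H|$ for all holomorphic $H$ on
$\mathcal V$.\\
{\rm (c)} $\Diff_w(M)$ is a group, and $u\circ f\in\gamma_w(M)$ for $f\in\Diff_w(M)$.
\end{prop}

\begin{proof}
Take $\bu$ from Lemma \ref{L:fixed}, with $L=1$ and $\eta$ small. Then (a) and (b)
follow from Proposition \ref{P:Fourier}(b) applied to $(\nabla u_l)$, $(yu_l)$ and
$(H(u_l))$. For (c), take a chain $\bF$ with limit $f$ from the same lemma. It
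satisfies the assumptions of Lemma \ref{L:comp}(b), so $f^{-1}\in\Diff_w(M)$. By Lemma
\ref{L:map}(a), it satisfies those of Lemma \ref{L:comp}(a) after restriction to a
small constant profile. So $u\circ f\in\gamma_w(M)$.
\end{proof}

By (b), $\gamma_w(M)$ is an algebra which contains the reciprocals of its positive
elements. Near the identity we need quantitative statements. We put
$$
d_B(g)=\|g-\id\|_B.
$$

\begin{prop}\label{P:small}
There is $A>1$ such that for all small $B$ and all $m\geq1$ we have
\begin{gather}
d_{B/A}([u])+\|Pu\|_{B/A}\leq C\|u\|_B,\label{EQ:chart}\\
d_{B/A}(g_1\circ\cdots\circ g_m)\leq C\sum_id_B(g_i),\qquad
d_{B/A}(g^{-1})\leq Cd_B(g),\label{EQ:prod}\\
d_{B/A}(ghg^{-1}h^{-1})\leq Cd_B(g)\,d_B(h),\label{EQ:comm}
\end{gather}
provided that the norms on the right are small. The constant $C$ and the required
smallness of these norms depend on $B$ and $m$, but $A$ and the range of $B$ do not.
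\end{prop}

\begin{proof}
In each case we estimate an approximation of type $(L,\frac14)$, with $L$ independent
of $B$ and $m$, and apply Proposition \ref{P:Fourier}(b). For \eqref{EQ:chart} we use
the Fourier chain and the sequence $(Pu_l)$. For the inverse we restrict the Fourier
chain of $g$ to the profile $a/2$ and use \eqref{EQ:C1} and Lemma \ref{L:comp}(b) with
$\Lambda=2$.

Let $\bG^i$ be the Fourier chain of $g_i$, and let $F^i_l=G^i_l\circ\cdots\circ G^m_l$.
By \eqref{EQ:C1}, Lemma \ref{L:map}(a) and downward induction on $i$, the map $F^i_l$
is defined on $M[ar_l/16]$, satisfies $\|DF^i_l\|\leq2$ there, and takes values in
$M[ar_l/2]$. We have
$$
F^i_l-\id=(G^i_l-\id)\circ F^{i+1}_l+(F^{i+1}_l-\id).
$$
Applying Lemma \ref{L:comp}(a) repeatedly, with rates decreasing from $\frac12$ to
$\frac14$, we obtain the estimate for the product.

In the same way Lemma \ref{L:comp}(a) gives
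$$
\|v\circ g\|_{B/A}\leq C\|v\|_B,\qquad \|v\circ g-v\|_{B/A}\leq C\|v\|_B\,d_B(g).
$$
For $g=\id+u$ and $h=\id+v$ we have
\begin{equation}\label{EQ:commid}
ghg^{-1}h^{-1}-\id=\big((u\circ h-u)-(v\circ g-v)\big)\circ(hg)^{-1}.
\end{equation}
So \eqref{EQ:comm} follows after replacing $A$ by a power of $A$.
\end{proof}

The next lemma is the source of the gain of regularity. It allows $L$ to be large if
$f$ contracts strongly at the points which it sends to the region where $\psi$ is
small.

\begin{lemma}\label{L:conj}
Let $f\in\Diff_w(M)$. Let a profile $\psi$ and a constant $L$ satisfy
$L\|Df\|<\psi\circ f$ on $M$. Then for all small $B$, and all chains $\bal$ of type
$(\psi,\frac13)$ and small size, we have
$$
d_{\kappa(L)B}(f^{-1}\circ\alpha_\infty\circ f)\leq C|\bal|.
$$
\end{lemma}

\begin{proof}
Choose $\sigma<1$ with $L\|Df\|<\sigma^2\psi\circ f$. Let $B$ be small. By Lemma
\ref{L:fixed}, $f^{-1}$ is the limit of an approximation $\bv$ of type $(\psi,1)$. By
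Lemmas \ref{L:fixed} and \ref{L:map}(b), $f$ is the limit of a chain $\bF$ of type
$(L,1)$ with $F_l(M[Lr_l])\subset M[\sigma^2r_l\psi]$. By \eqref{EQ:C1} and Lemma
\ref{L:map}(b), $\alpha_l$ maps $M[\sigma r_l\psi]$ into $M[\sqrt\sigma r_l\psi]$. The
two parts of Lemma \ref{L:comp}(a) now give
$$
|(\bv\circ\bal-\bv)\circ\bF|_{L,1/4}\leq C|\bv\circ\bal-\bv|_{\sigma\psi,3/10}\leq C|\bal|.
$$
The limit of the approximation on the left is $f^{-1}\circ\alpha_\infty\circ f-\id$. It
remains to apply Proposition \ref{P:Fourier}(b).
\end{proof}

\section{Fragmentation without compact supports}
\label{SEC:frag}

We will use H\"ormander's $L^2$ estimate in the following form, see
\cite[Chapter VIII, Section 6]{De}. Let $\Omega$ be a Stein manifold of dimension $n$
with a K\"ahler metric. Let $E$ be a Hermitian line bundle whose curvature form is
bounded below by the K\"ahler form. Then every $\bar\partial$-closed $E$-valued
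$(n,1)$-form $g$ in $L^2$ equals $\bar\partial h$ for some $h$ with
$\|h\|_{L^2}\leq\|g\|_{L^2}$.

We apply this to Stein open subsets $\Omega$ of $M[R/2]$, with the Euclidean metric. For
$E$ we take the anticanonical bundle with the additional weight $e^{-C|z|^2}$, where
$C$ is large. Choosing the solution of least norm, we obtain a linear operator
$T_\Omega$ which solves $\bar\partial T_\Omega g=g$ for closed $(0,1)$-forms $g$. It is
bounded in $L^2(\Omega)$ by a constant independent of $\Omega$.

\begin{lemma}\label{L:linear}
Let $\psi$ be a profile, and let $p_1,p_2\geq0$ be smooth functions on $M$ with disjoint
supports. Put $\psi_i=\psi+p_i$. For small $t$ there are linear operators $S_1,S_2$,
where $S_i$ maps real holomorphic $L^2$ functions on $M[t\psi]$ to such functions on
$M[t\psi_i]$, such that $S_1u+S_2u=u$ on $M[t\psi]$. Their $L^2$ operator norms are
bounded uniformly in $t$.
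\end{lemma}

\begin{proof}
Let $\Psi=\psi+p_1+p_2$ and $\Omega=M[t\Psi]$. For small $t$ the defining function
$\rho(z)^2-t^2\Psi(x(z))^2$ is strictly plurisubharmonic on $X$, so $\Omega$ is Stein.
Choose $\chi\in C^\infty(M)$ equal to $0$ near the support of $p_1$ and to $1$ near the
support of $p_2$. We regard it as the function $\chi(x(z))$ on $X$. Then $\chi u$,
$(1-\chi)u$ and $g=u\bar\partial\chi$ extend smoothly by zero to $M[t\psi_1]$,
$M[t\psi_2]$ and $\Omega$, respectively, and $\bar\partial g=0$. The functions
$$
\chi u-T_\Omega g\qquad\text{and}\qquad(1-\chi)u+T_\Omega g
$$
are holomorphic and have sum $u$. To make them real, we replace each of them, say
$v(z)$, by $\frac12(v(z)+\overline{v(\bar z)})$.
\end{proof}

We now prove the corresponding statement for composition. We say that chains of
bounded size depend continuously on a parameter if each term does so, for locally
uniform convergence. Their limits then depend continuously on it, for uniform
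convergence on $M$.

\begin{prop}\label{P:split}
Let $\psi,\psi_1,\psi_2$ be as in Lemma \ref{L:linear}. Let $0<\sigma<1$, let
$\theta'<\theta$, and let $B$ be small. Then to every chain $\bG$ of type $(\psi,\theta)$
and small size one can assign, continuously, chains $\bal$ and $\bbe$ of types
$(\sigma\psi_1,\theta')$ and $(\sigma\psi_2,\theta')$ such that
$$
G_\infty\circ\alpha_\infty=\beta_\infty,\qquad|\bal|+|\bbe|\leq C|\bG|.
$$
\end{prop}

\begin{proof}
Put $\sigma_*=(1-\sigma)/3$ and
$$
t_l=(\sigma+2^{-l}\sigma_*)r_l,\qquad\delta_l=2^{-l-2}\sigma_*r_l,\qquad
\eps_l=|\bG|e^{-\theta m_l}.
$$
Then $t_l-2\delta_l\geq\max\{t_{l+1},\sigma r_l\}$. By Lemma \ref{L:map}(b) we can fix a
small $\eta$ such that, for small $B$, every real map $M[t_l\psi]\to X$ which is
$\eta$-close to $\id$ takes values in $M[(1-\sigma_*)r_l\psi]$.

We argue by induction, starting from $\alpha_{-1}=\beta_{-1}=\id$. Suppose that
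$\alpha=\alpha_{l-1}$ and $\beta=\beta_{l-1}$ are real maps into $X$ which are
$\eta$-close to $\id$ on $M[t_l\psi_1]$ and $M[t_l\psi_2]$, respectively. Suppose also
that
\begin{equation}\label{EQ:ind}
E:=G_l\circ\alpha-\beta\quad\text{satisfies}\quad|E|\leq2\eps_l\quad\text{on }M[t_l\psi].
\end{equation}
This holds for $l=0$. The map $D\beta(z):T_zX\to T_{\beta(z)}X$ has an inverse of norm
at most $2$. So
$$
Y=(D\beta)^{-1}P(\beta)E
$$
is a real holomorphic vector field on $M[t_l\psi]$, with $|Y|\leq C\eps_l$. We apply
Lemma \ref{L:linear} with $t=t_l$ to its components, and put $Y_i=PS_iY$. Then
$Y_1+Y_2=Y$. By \eqref{EQ:Cauchy}, $|Y_i|\leq C\delta_l^{-n}\eps_l$ on
$M[(t_l-\delta_l)\psi_i]$. On these tubes we define
$$
\alpha_l=\pi(\alpha-D\alpha\,Y_1),\qquad\beta_l=\pi(\beta+D\beta\,Y_2).
$$
By \eqref{EQ:Cauchy} again,
\begin{equation}\label{EQ:incr}
|\alpha_l-\alpha_{l-1}|+\|\nabla(\alpha_l-\alpha_{l-1})\|\leq C\delta_l^{-n-1}\eps_l
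\quad\text{on }M[(t_l-2\delta_l)\psi_1],
\end{equation}
and similarly for $\beta_l$. By \eqref{EQ:sum}, the sum of the right-hand sides over all
$l$ is at most $C|\bG|$. So $\alpha_l$ and $\beta_l$ remain $\eta$-close to $\id$, if
first $B$ and then $|\bG|$ are small.

Next we estimate the new error at a point $z\in M[t_{l+1}\psi]$. The map $G_l\circ\pi$ is
holomorphic and bounded on the ball of radius $cr_l$ about $\alpha(z)$ in $\C^d$. For
small $|\bG|$ we have $|D\alpha\,Y_1|\leq cr_l/2$. Since $D(G_l\circ\alpha)=D\beta+DE$,
Taylor's formula gives
\begin{align*}
G_l\circ\alpha_l-\beta_l
&=E-(D\beta+DE)Y_1-D\beta\,Y_2+O(\delta_l^{-2n-2}\eps_l^2)\\
&=(E-P(\beta)E)-DE\,Y_1+O(\delta_l^{-2n-2}\eps_l^2).
\end{align*}
Both $\beta$ and $\beta+E$ take values in $X$, so the first term is $O(\eps_l^2)$ by
\eqref{EQ:tangent}. The second is $O(\delta_l^{-n-1}\eps_l^2)$ by \eqref{EQ:Cauchy}. As
$m_{l+1}=\frac32m_l$, we obtain
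$$
|G_l\circ\alpha_l-\beta_l|\leq C|\bG|\delta_l^{-2n-2}e^{-\theta m_l/2}\,\eps_{l+1}\leq\eps_{l+1}
$$
for small $|\bG|$, uniformly in $l$. Also $|(G_{l+1}-G_l)\circ\alpha_l|\leq\eps_{l+1}$ at
$z$. Hence \eqref{EQ:ind} holds for $l+1$.

By \eqref{EQ:incr} and \eqref{EQ:sum}, the sequences $\bal$ and $\bbe$ are chains of the
required types and sizes. By \eqref{EQ:ind}, $G_\infty\circ\alpha_\infty=\beta_\infty$.
Finally, bounded locally uniform convergence implies convergence in $L^2$. So each step
of the construction is continuous in $\bG$.
\end{proof}

We can now prove the fragmentation theorem. It is essential that the lower bound $a/2$
in it depends neither on the cover nor on $K$.

\begin{thm}\label{THM:frag}
Let $U_1,\ldots,U_k$ be an open cover of $M$, and let $K>0$. There are profiles $\psi_i$
with
$$
\psi_i\geq a/2\ \text{ on }M,\qquad\psi_i\geq K\ \text{ on }M\setminus U_i,
$$
such that the following holds for all small $B$. For $u:M\to\R^d$ with $\|u\|_B$ small,
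there are chains $\bal^i$ of type $(\psi_i,\frac13)$ and a chain $\bbe$ of type
$(K,\frac13)$ such that
$$
[u]\circ\alpha^1_\infty\circ\cdots\circ\alpha^k_\infty=\beta_\infty.
$$
These chains have size at most $C\|u\|_B$, and they depend continuously on $u$ in the
uniform topology.
\end{thm}

\begin{proof}
Choose compact sets $V_i\subset U_i$ which cover $M$. For each $i$ choose smooth
functions $p_i,q_i\geq0$ with disjoint supports, such that $p_i=2K$ on $M\setminus U_i$
and $q_i=2K$ on $V_i$. Put $\sigma=2^{-1/k}$, $\varphi_0=a$, and
$$
\psi_i=\sigma(\varphi_{i-1}+p_i),\qquad\varphi_i=\sigma(\varphi_{i-1}+q_i).
$$
Then the $\psi_i$ have the stated lower bounds. Also $\varphi_k\geq q_i/2$ for every
$i$, so that $\varphi_k\geq K$.

Let $\bG^0$ be the Fourier chain of $[u]$, which depends continuously on $u$. We apply
Proposition \ref{P:split} $k$ times, with rates decreasing from $\frac12$ to $\frac13$.
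At step $i$ we obtain chains $\bal^i$ and $\bG^i$, with profiles $\psi_i$ and
$\varphi_i$, such that $G^{i-1}_\infty\circ\alpha^i_\infty=G^i_\infty$. We take
$\bbe=\bG^k$.
\end{proof}

\section{Normal subgroups of $\Diff_w(M)$ and $\Diff_{(w)}(M)$}
\label{SEC:normal}

In this section $N\neq\{\id\}$ is a normal subgroup of $\Diff_w(M)$. It is not assumed
to be closed. We write $g\equiv h$ if $gh^{-1}\in N$.

\begin{lemma}\label{L:contract}
For every $x\in M$ and $\eta>0$ there are $h,f\in N$ such that $h(x)\neq x$ and
$\|Df(f^{-1}(x))\|<\eta$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the group of $C^\infty$ diffeomorphisms isotopic to the identity,
with the $C^1$ topology. Truncating the Fourier series and applying $\pi$, we see that
the analytic elements are dense in $\mathcal D$. Hence the closure $\overline N$ is
normal in $\mathcal D$. Both conditions are open, so it suffices to find $h$ and $f$ in
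$\overline N$.

The element $h$ exists because $\mathcal D$ is transitive on $M$. Take a ball $O$ about
$x$ with $h(O)\cap O=\emptyset$. Take $g\in\mathcal D$ supported in $O$, with $g(x)=x$
and $Dg(x)=\frac\eta2I$. Then $f=ghg^{-1}h^{-1}$ belongs to $\overline N$ and equals $g$
on $O$.
\end{proof}

We first show that, modulo $N$, the decay of Fourier coefficients can be improved.

\begin{prop}\label{P:gain}
Let $Q\geq1$, and let $B$ be small. Then for $u:M\to\R^d$ with $\|u\|_B$ small there is
$\Phi(u)\in\Diff_w(M)$ such that
$$
\Phi(u)\equiv[u],\qquad d_{QB}(\Phi(u))\leq C\|u\|_B.
$$
The map $\Phi$ is continuous for the uniform topologies.
\end{prop}

\begin{proof}
Choose $L$ with $\kappa(L)\geq A^2Q$. By Lemma \ref{L:contract} and compactness, there
are $f_1,\ldots,f_k\in N$ such that the open sets
$$
U_i=\{f_i(x):\ L\|Df_i(x)\|<a/2\}
$$
cover $M$. Choose $K\geq L$ with $K>L\|Df_i\|$ on $M$ for all $i$, and apply Theorem
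\ref{THM:frag}. Then $L\|Df_i(x)\|<\psi_i(f_i(x))$, whether or not $f_i(x)$ lies in $U_i$.
Put $g_i=f_i^{-1}\circ\alpha^i_\infty\circ f_i$. By Lemma \ref{L:conj} and Proposition
\ref{P:Fourier}(b),
$$
d_{A^2QB}(g_i)+d_{A^2QB}(\beta_\infty)\leq C\|u\|_B.
$$
Since $f_i\in N$, we have $g_i\equiv\alpha^i_\infty$. Therefore
$$
\Phi(u):=\beta_\infty\circ g_k^{-1}\circ\cdots\circ g_1^{-1}\equiv[u].
$$
The estimate follows from \eqref{EQ:prod}. The continuity follows from Theorem
\ref{THM:frag}, because the homeomorphisms of $M$ form a topological group.
\end{proof}

Next we deal with the low frequencies. Let $\nn_B$ be the set of vector fields $W$ for
which there is a curve $\nu_t\in N$, defined for small $|t|$ and continuous in the
uniform topology, such that
$$
d_B(\nu_t)=O(|t|),\qquad(\nu_t-\id)/t\to W\ \text{ uniformly as }t\to0.
$$
Such a field satisfies $\|W\|_B<\infty$. By \eqref{EQ:interp} the convergence also holds
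in $\|\cdot\|_{B/2}$, and hence in every $C^k$. The algebraic identities in the next proof
are of the kind used for ideals in Lie algebras of vector fields, see Grabowski
\cite{Gra}.

\begin{lemma}\label{L:low}
There is $B_1>0$ such that $Py\in\nn_{B_1}$ for every finite sum $y=\sum y_je_j$ with
$y_j\in\R^d$.
\end{lemma}

\begin{proof}
We start with three observations, in which $B$ is small.

(i) Any linear combination of elements of $\nn_B$ belongs to $\nn_{B/A}$. To see this,
rescale the curves, compose them, and use \eqref{EQ:prod}.

(ii) If $W\in\nn_B$ and $T$ is a vector field with $\|T\|_B<\infty$, then the Lie bracket
$[T,W]$ belongs to $\nn_{B/A^2}$. Indeed, let $\nu$ be the curve for $W$. Put
$\tau=|t|^{1/2}$, $h=\nu_\tau$ and $g=\pi(\id\pm\tau T)$, with the sign of $t$. Then
$ghg^{-1}h^{-1}\in N$, and $d_{B/A^2}(ghg^{-1}h^{-1})=O(|t|)$ by \eqref{EQ:chart} and
\eqref{EQ:comm}. By \eqref{EQ:commid} this commutator equals
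$\id+t(DT\,W-DW\,T)+o(t)$ uniformly.

(iii) For every $x\in M$ there are $B>0$ and $W\in\nn_B$ with $W(x)\neq0$. Indeed, take
$h\in N$ with $h(x)\neq x$. There is a smooth vector field $Y$ for which $W=Y-h^*Y$ does
not vanish at $x$, and by approximation we can take $Y$ analytic. For small $B$, the map
$g_t=\pi(\id+tY)$ defines a constant chain of type $(1,\frac13)$ and size $O(|t|)$. By
Lemma \ref{L:conj} with small $L$, and by \eqref{EQ:prod}, the curve
$g_t\circ(h^{-1}g_th)^{-1}\in N$ shows that $W\in\nn_{B'}$ for some $B'>0$.

For $x$ and $W$ as in (iii), let $v$ be the square of an affine function on $\R^d$ which
vanishes at $x$ and has non-zero derivative in the direction $W(x)$. Put $\phi=Wv$ and
$b=W\phi$. Then $b(x)\neq0$. By (ii), the field $\phi W=[W,vW]$ belongs to some $\nn_B$.
For any vector field $T$ we have
$$
\Gamma(T):=[T,\phi W]-[\phi T,W]=(T\phi)W+bT,
$$
and consequently
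\begin{equation}\label{EQ:ideal}
b^2T=\Gamma\big(bT-\tfrac12(T\phi)W\big).
\end{equation}
By compactness we can choose finitely many such $W_i,\phi_i,b_i$, with corresponding maps
$\Gamma_i$, so that $\sum b_i^2>0$ on $M$. We take $T=Py/\sum b_i^2$ and sum
\eqref{EQ:ideal} over $i$. This gives $Py=\sum\Gamma_i(T_i)$, where
$T_i=b_iT-\frac12(T\phi_i)W_i$.

The fields $T_i$ and $\phi_iT_i$ have the form $\Xi y$, with matrices $\Xi$ independent of
$y$. By Proposition \ref{P:group} the entries of these matrices belong to $\gamma_w(M)$,
and $\|\Xi y\|_{B'}<\infty$ for some $B'>0$ independent of $y$. The lemma now follows from
(ii) and (i).
\end{proof}

\begin{prop}\label{P:open}
For every $B'>0$ there is $\eps'>0$ such that $N$ contains all $g\in\Diff_w(M)$ with
$d_{B'}(g)\leq\eps'$.
\end{prop}

\begin{proof}
Put $Q=2A^2$. We may assume that $B_1$ in Lemma \ref{L:low} is small. Fix $B$ so small
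that Proposition \ref{P:gain} applies and $QB\leq\min\{B',B_1/2\}$. We will choose
$\eta\in(0,1)$, then an integer $J$, and then $\eps\in(0,\eta)$. The constants $C$ below,
and those in \eqref{EQ:cancel}, are independent of these three choices. The set
$$
\mathcal K=\{u:M\to\R^d:\ \|u\|_B\leq\eps\}
$$
is convex, and compact in the uniform topology.

For $u\in\mathcal K$ put
$$
v=\Phi(u)-\id,\qquad y=-\sum_{j\leq J}\widehat v(j)e_j.
$$
Then $\|y\|_{QB}\leq\|v\|_{QB}\leq C\eps$. So we can choose $J$, depending on $\eta$ but
not on $\eps$, such that $|v+y|\leq\eta\eps$ on $M$.

Fix a basis $y^1,\ldots,y^m$ of the space of all $\R^d$-valued sums over $j\leq J$. Let
$\nu^i_t$ be the curves given by Lemma \ref{L:low} for $Py^i$. Write $y=\sum t_iy^i$, and
put
$$
\nu_y=\nu^1_{t_1}\circ\cdots\circ\nu^m_{t_m}\in N.
$$
As $t=(t_1,\ldots,t_m)\to0$, the function $\nu_y-\id-Py$ is $o(|t|)$ uniformly on $M$. By
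\eqref{EQ:prod} it is $O(|t|)$ in the norm $\|\cdot\|_{B_1/A}$. By \eqref{EQ:interp} it is
therefore $o(|t|)$ in $\|\cdot\|_{B_1/(2A)}$. Thus, for $\eps$ small,
$$
\|\nu_y-\id-Py\|_{QB/A}\leq\eta\eps.
$$
Together with \eqref{EQ:chart} this gives $d_{QB/A}(\nu_y)\leq C\eps$.

Now let $d_{B'}(g)\leq\eps':=\eta\eps$, and define
$$
\Theta(u)=g\circ\nu_y\circ\Phi(u)-\id.
$$
This map is continuous on $\mathcal K$ for the uniform topology. By \eqref{EQ:prod} with
three factors, $\|\Theta(u)\|_{2B}\leq C\eps$. On the other hand, $v$ and $\nu_y-\id$ are
$O(\eps)$ in $C^1(M)$, and $v-Pv=O(\eps^2)$ by \eqref{EQ:tangent}. So uniformly on $M$ we
have
\begin{equation}\label{EQ:cancel}
\Theta(u)=v+Py+O(\eta\eps+\eps^2)=P(v+y)+O(\eta\eps)=O(\eta\eps).
\end{equation}
By \eqref{EQ:interp}, $\|\Theta(u)\|_B^2\leq C\eta\eps^2$. We choose $\eta$ with
$C\eta\leq1$. Then $\Theta$ maps $\mathcal K$ into itself, and by Schauder's theorem it has
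a fixed point $u$. For this $u$ the map $\id+u=g\circ\nu_y\circ\Phi(u)$ takes values in
$M$, so it equals $[u]$. Hence
$$
[u]=g\circ\nu_y\circ\Phi(u)\equiv g\circ[u],
$$
which means that $g\in N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
\textbf{(R)} We have to show that every $g\in\Diff_w(M)$ belongs to $N$. Subdivide a
smooth isotopy from $\id$ to $g$, and approximate the intermediate maps in $C^1$ by
analytic diffeomorphisms. This writes $g$ as a product of elements of $\Diff_w(M)$ which
are as close to $\id$ in $C^1$ as we wish. So we may assume that $u=g-\id$ is small in
$C^1$. By Proposition \ref{P:group}(b), the maps $g_\tau=\pi(\id+\tau u)$,
$0\leq\tau\leq1$, then belong to $\Diff_w(M)$. They join $\id$ to $g$.

Fix $\tau$, and put $p=(\id+\tau u)\circ g_\tau^{-1}$ and $q=u\circ g_\tau^{-1}$. These
functions belong to $\gamma_w(M)$, and $\pi(p)=\id$. We have
$$
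g_{\tau+t}\circ g_\tau^{-1}-\id=tH_t(p,q),\qquad
H_t(\zeta,\xi)=\frac{\pi(\zeta+t\xi)-\pi(\zeta)}t.
$$
For small $t\neq0$ the functions $H_t$ are holomorphic and uniformly bounded on a fixed
neighbourhood of the range of $(p,q)$. By Proposition \ref{P:group}(b),
$d_{B'}(g_{\tau+t}\circ g_\tau^{-1})\leq C|t|$ for some $B'>0$. By Proposition
\ref{P:open}, $g_{\tau+t}\equiv g_\tau$ for small $t$. So the coset of $g_\tau$ is locally
constant in $\tau$, and $g=g_1\equiv g_0=\id$.

\medskip
\textbf{(B)} We show that any two elements $f,g$ of $\Diff_{(w)}(M)$ lie in a group
$\Diff_{\widetilde w}(M)\subset\Diff_{(w)}(M)$, for some weight $\widetilde w$. By the
definition of the Beurling class, there is a non-decreasing unbounded function $\ell$ on
$[1,\infty)$, with $\ell(1)=1$, such that
$$
|\widehat f(j)|+|\widehat g(j)|\leq Ce^{-\ell(\jp j)w(\jp j)}.
$$
Put
$$
\widetilde w(t)=\inf_{\tau\geq1}\ \ell(\tau)\max\{w(t),\,t\,w(\tau)/\tau\}.
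$$
The two monotonicity conditions on a weight are preserved by maxima and infima, and
$\widetilde w(1)=1$. So $\widetilde w$ is a weight. Taking $\tau=t$ we get
$\widetilde w\leq\ell w$, whence $f,g\in\Diff_{\widetilde w}(M)$. For every $\tau_0\geq1$
we have
$$
\frac{\widetilde w(t)}{w(t)}\geq\min\Big\{\ell(\tau_0),\ \frac{w(\tau_0)}{\tau_0}\,\frac t{w(t)}\Big\}.
$$
Since $w(t)/t\to0$, it follows that $\widetilde w(t)/w(t)\to\infty$. Therefore
$\gamma_{\widetilde w}(M)\subset\gamma_{(w)}(M)$.

This shows that $\Diff_{(w)}(M)$ is a group. If $f\neq\id$, then by part (R) for
$\widetilde w$, the element $g$ is a product of conjugates of $f^{\pm1}$. So this group is
simple.
\end{proof}

\end{document}
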